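\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{examp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\bbC}{\mathbb C}\nc{\bbP}{\mathbb P}\nc{\bfE}{\mathbf E}
\nc{\calA}{\mathcal A}\nc{\calB}{\mathcal B}\nc{\calH}{\mathcal H}
\nc{\calL}{\mathcal L}\nc{\calM}{\mathcal M}\nc{\calO}{\mathcal O}
\nc{\calP}{\mathcal P}\nc{\calS}{\mathcal S}\nc{\calU}{\mathcal U}\nc{\calZ}{\mathcal Z}
\nc{\fa}{\mathfrak a}\nc{\fb}{\mathfrak b}\nc{\fg}{\mathfrak g}\nc{\fn}{\mathfrak n}
\nc{\fp}{\mathfrak p}\nc{\ft}{\mathfrak t}\nc{\fu}{\mathfrak u}\nc{\fz}{\mathfrak z}
\nc{\cg}{\check{\mathfrak g}}\nc{\cn}{\check{\mathfrak n}}\nc{\crho}{\check\rho}
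\nc{\csm}{c_{\mathrm{SM}}}\nc{\ssm}{s_{\mathrm{SM}}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hom}{Hom}

\title[Chern classes of Schubert cells and the Gaudin model]{Chern classes of Schubert cells and the Langlands dual Gaudin model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the non-equivariant structure constants for the Segre--Schwartz--MacPherson classes of Schubert cells in any flag variety $G/P$ are, up to sign, the multiplicities of one eigenvalue in a Gaudin model for the Langlands dual Lie algebra. This covers all the Schubert structure constants, in every Lie type. We also bound each constant by an explicit tensor product multiplicity of the dual Lie algebra, and by a value of its Kostant partition function. The multiplicity one theorem for the Belkale--Kumar product on $G/B$ follows from the value at zero.
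\end{abstract}
\maketitle

\section{Introduction}
The structure constants of the Schubert basis of a Grassmannian are the Littlewood--Richardson coefficients, which are also the tensor product multiplicities of a general linear group. This coincidence has been explained through invariant theory \cite{B04} and through the Gaudin model \cite{MTV09}. For the complete flag variety of type A, the Schubert structure constants are multiplicities in filtrations of modules over a Borel subalgebra \cite{W15}. Very recently, Spink and Tewari \cite{ST26} expressed them as weighted sums of squares, and Hodges and Yin \cite{HY26} found a counting rule which places them in the class $\#\mathrm P$.

The Schubert structure constants belong to a larger family. The Segre--Schwartz--MacPherson (SSM) classes of the Schubert cells form an inhomogeneous basis of $H^*(G/B)$, whose lowest terms are the Schubert classes \cite{AM16,AMSS23}. The structure constant $c_{u,v}^w$ of this basis is the Euler characteristic of an intersection of three Schubert cells in general position. When $\ell(w)=\ell(u)+\ell(v)$, it is the usual Schubert structure constant. Su \cite{Su19} gave a formula for $c_{u,v}^w$, whose terms can cancel. Sch\"urmann, Simpson and Wang \cite{SSW25} proved the conjectured inequality $(-1)^{\ell(w)-\ell(u)-\ell(v)}c_{u,v}^w\geq0$. Knutson and Zinn-Justin \cite{KZJ21} obtained puzzle formulae for the partial flag varieties of type A with at most four steps, which are positive for at most three steps.

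Our main result is a representation theoretic interpretation of all these numbers, uniform in the Lie type. Let $\cg$ be the Langlands dual Lie algebra, with fundamental weights $\varpi_1,\dots,\varpi_r$ and $\crho=\sum\varpi_i$. Denote its Verma modules by $M(\lambda)$ and its finite dimensional simple modules by $V(\lambda)$. For a $\cg$-module $X$, let $X[\nu]$ be the weight $\nu$ subspace of $X/\cn_-X$. When $X$ is finite dimensional, this is the multiplicity space of $V(\nu)$. For $w$ in the Weyl group $W$, put
\[\lambda_w:=w^{-1}\crho-\crho=-\sum_{\alpha>0,\ w\alpha<0}\check\alpha.\]
Consider the module
\begin{equation}\label{equ:V}
V_k:=V(k\crho)\otimes V(\varpi_1)^{\otimes k}\otimes\cdots\otimes V(\varpi_r)^{\otimes k},
\end{equation}
and attach its $m=kr+1$ factors to distinct points $z_1,\dots,z_m\in\bbC\setminus\{0,1\}$. The Gaudin algebra $\calA\subset U(\cg)^{\otimes(m+2)}$ of the points $0,1,z_1,\dots,z_m$ is a commutative algebra commuting with the diagonal action of $\cg$, see \cite{FFR94}. The invariants in $\bbC\otimes\bbC\otimes V_k$ form a line, on which $\calA$ acts by a character $q_0$. We write $\mult(q_0,H)$ for the dimension of the generalized $q_0$-eigenspace of an $\calA$-module $H$.

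\begin{thm}\label{thm:main}
Let $k$ be sufficiently large and let $z_1,\dots,z_m$ be generic. Then for all $u,v,w\in W$,
\[(-1)^{\ell(w)-\ell(u)-\ell(v)}c_{u,v}^w=\mult\Big(q_0,\big(M(\lambda_u)\otimes M(\lambda_v)\otimes V_k\big)[\lambda_w]\Big).\]
\end{thm}

By \cite{Su19}, the left hand side is also the structure constant for the Chern--Schwartz--MacPherson (CSM) classes. For $k=0$, an inequality remains true, and it gives the following bound. Let $\calP(\kappa)$ be the number of ways to write $\kappa$ as a sum of positive \emph{coroots} of $G$.

\begin{thm}\label{thm:bound}
For all $u,v,w\in W$,
\[|c_{u,v}^w|\leq\calP(\lambda_u+\lambda_v-\lambda_w).\]
\end{thm}

Both theorems are extended to partial flag varieties in Theorem \ref{thm:Pcase}, where the partition function is replaced by a tensor product multiplicity of $\cg$. Since $\calP(0)=1$, Theorem \ref{thm:bound} implies that the structure constants of the Belkale--Kumar product \cite{BK06} on $G/B$ are $0$ or $1$. This was conjectured by Belkale and Kumar and proved by Francone and Ressayre \cite{FR23}; see \cite{DR17} for the classical groups. Theorem \ref{thm:main} also shows that $c_{u,v}^w$ vanishes only when the three cells do not meet, see Corollary \ref{cor:support}.

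The link between Schubert cells and the Gaudin model goes back to Mukhin and Varchenko \cite{MV04} and Frenkel \cite{F04a}. The characters of $\calA$ are $G$-opers on $\bbP^1$. The Miura structures on an oper without monodromy form a copy of $G/B$, and prescribing their residues at three points cuts out an intersection of three Schubert cells. We have to determine the multiplicity which such an intersection, of any dimension, contributes to the spectrum. For this, we deform the highest weights. The opers near $q_0$ become Fuchsian systems with three poles, and Rybnikov's theorem \cite{R20} identifies the eigenvalues with the triangular systems. Their number is then compared with the number of zeros of a logarithmic form on the intersection.

We do not obtain a combinatorial rule for $c_{u,v}^w$, and our bounds are not equalities in general. The equivariant constants are not treated here.

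In Section \ref{sec:Chern}, we express the structure constants as degrees of finite maps. Section \ref{sec:opers} introduces opers and reduces the two theorems above to Theorem \ref{thm:general}, whose proof occupies Section \ref{sec:proof}. The partial flag varieties are discussed in Section \ref{sec:P}.

\subsection*{Notation.}
The group $G$ is simple of adjoint type over $\bbC$, with opposite Borel subgroups $B,B^-$, unipotent radicals $U,U^-$, and $T=B\cap B^-$. The Lie algebras of $G,B,U,T$ are $\fg,\fb,\fn,\ft$, and the adjoint action is written $g\xi$. Let $R^+$ be the positive roots, $\alpha_1,\dots,\alpha_r$ the simple roots, $w_0\in W$ the longest element, and $N:=|R^+|-r$. The weights of $\cg$ are the elements of $\ft$, and the integral weights are the cocharacters of $T$. Put $\calB=G/B$, $X(w)^\circ=BwB/B$ and $Y(w)^\circ=B^-wB/B$. For $E=gB\in\calB$, let $\fb_E=g\fb$ and $\fn_E=g\fn$. If $\xi\in\fb_E$, then $\xi_E\in\ft$ denotes the image of $g^{-1}\xi$ in $\fb/\fn$.

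\section{Triple intersections of Schubert cells}\label{sec:Chern}
In this section, we recall the structure constants and realize them as degrees of finite maps.

\subsection{Preliminaries}
MacPherson \cite{M74} attaches a class $\csm(Z)\in H^*(X)$ to every constructible subset $Z$ of a smooth projective variety $X$. The SSM class is $\ssm(Z):=\csm(Z)/c(TX)$. The integers $c_{u,v}^w$ are defined by
\[\ssm(Y(u)^\circ)\cup\ssm(Y(v)^\circ)=\sum_wc_{u,v}^w\,\ssm(Y(w)^\circ)\in H^*(\calB).\]
By \cite[Theorem 1.2]{Sch17} and \cite[Section 2.3]{Su19}, for generic $g,h\in G$,
\begin{equation}\label{equ:euler}
c_{u,v}^w=\chi\big(Y(u)^\circ\cap gY(v)^\circ\cap hX(w)^\circ\big).
\end{equation}

For use in Section \ref{sec:P}, we work in a slightly more general setting. Fix subsets $I_1,I_2\subset\{1,\dots,r\}$, and let $I_3=I_1\cap I_2$. For Theorems \ref{thm:main} and \ref{thm:bound}, all three are empty. Let $W_i\subset W$ be the subgroup generated by the simple reflections in $I_i$. Fix $u,v,w\in W$, of minimal length in $uW_1$, $vW_2$, $wW_3$ respectively, and put
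\begin{equation}\label{equ:c}
c:=\sum_{x\in W_1,\ y\in W_2}c_{ux,vy}^w,\qquad d:=\ell(w)-\ell(u)-\ell(v).
\end{equation}
Let $P_i\supset B^-$ be the parabolic subgroup of type $I_i$, with Lie algebra $\fp_i$ and Levi subgroup $L_i\supset T$. Let $\fu_i$ be the nilradical of $\fp_i$, and let $\fz_i\subset\ft$ be the Lie algebra of the center of $L_i$. Set
\[x_1=u,\qquad x_2=v,\qquad x_3=w_0w.\]
For a triple of flags $\bfE=(E_1,E_2,E_3)$ with $E_i=g_iB$, define
\[Y_\bfE:=\bigcap_{i=1}^3g_iBx_iP_i/P_3\subset G/P_3.\]
The Chevalley involution exchanges $B$ and $B^-$ and acts trivially on $W$. Moreover, $X(w)^\circ$ maps isomorphically to its image in the partial flag variety of type $I_3$. Hence, by Equation \eqref{equ:euler}, $c=\chi(Y_\bfE)$ for generic $\bfE$. In that case $Y_\bfE$ is smooth of dimension $d$, or empty.

\subsection{A finite map}
\begin{defin}
A triple $\bfE\in\calB^3$ is \emph{free} if $\fb_{E_1}\cap\fb_{E_2}\cap\fb_{E_3}=0$. It is \emph{transverse} if it is free and, for every $F\in\calB$, the three subspaces $\fn_{E_i}\cap\fn_F$ are linearly independent.
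\end{defin}
Both conditions are open, since $\calB$ is projective. The space $\fn_{E_i}\cap\fn_F$ is the conormal space at $F$ of the Schubert cell relative to $E_i$ which contains $F$. So the transverse triples are dense, by Kleiman's theorem.

Let
\[\fa:=\{t=(t_1,t_2,t_3)\in\fz_1\times\fz_2\times\fz_3\mid t_1+t_2+t_3=0\}\simeq\fz_1\times\fz_2,\]
and let $\fa^\circ\subset\fa$ be the dense open set where each $t_i$ has centralizer $L_i$. Define $\calL$ to be the variety of all $(\bfE,\xi,t)$ with $\bfE$ free, $t\in\fa$, and $\xi=(\xi_1,\xi_2,\xi_3)$ satisfying
\begin{equation}\label{equ:L}
\xi_i\in\fb_{E_i},\qquad(\xi_i)_{E_i}=x_it_i,\qquad\xi_1+\xi_2+\xi_3=0.
\end{equation}
By taking orthogonal complements, freeness means that $\fn_{E_1}+\fn_{E_2}+\fn_{E_3}=\fg$. Thus $\calL$ is a vector bundle over the set of free triples. On each fiber, the linear map $t$ is onto $\fa$, with kernel of dimension $3|R^+|-\dim\fg=N$.

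Let $\calL^\circ\subset\calL$ be the preimage of $\fa^\circ$. Let $\calZ\subset\calL^\circ\times G/P_3$ be the closed subscheme of points $(\bfE,\xi,t,gP_3)$ such that
\begin{equation}\label{equ:Z}
g^{-1}\xi_i\in t_i+\fu_i,\qquad i=1,2,3.
\end{equation}
Finally, let $\Lambda\subset\calL$ be the closure of the image of $\calZ$. It is stable under scaling of $(\xi,t)$.

\begin{prop}\label{prop:degree}
\begin{enumerate}
\item The scheme $\calZ$ is smooth of pure dimension $\dim(\calB^3\times\fa)$, and it maps isomorphically onto $\Lambda\cap\calL^\circ$.
\item If $(\bfE,\xi,0)\in\Lambda$, then $\xi_1,\xi_2,\xi_3\in\fn_F$ for some $F\in\calB$. If in addition $\bfE$ is transverse, then $\xi=0$.
\item Over the transverse triples, the projection $\Lambda\to\calB^3\times\fa$ is finite of degree $(-1)^dc$. In particular, $(-1)^dc=|c|$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) For $t\in\fa^\circ$, the unipotent radical of $P_i$ acts simply transitively on $t_i+\fu_i$. Hence $G\times_{P_3}(t_3+\fu_3)$ maps isomorphically onto the adjoint orbit of $t_3$. So the proper map $\calZ\to\calL^\circ$ is a closed embedding.

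The zero scheme of the vector field $t_i$ on $\calB$ is smooth, with components $L_ix^{-1}B/B$ for $x\in W/W_i$. On such a component, $(t_i)_E=xt_i$. Therefore, the first two conditions in \eqref{equ:L} select one component, a flag variety of $L_i$. A point of $\calZ$ is thus obtained by choosing $t$ and $gP_3$, then arbitrary $\xi_1,\xi_2$ satisfying \eqref{equ:Z}, and then the three flags $E_i$, subject to the open condition of freeness. The condition \eqref{equ:Z} on $\xi_3$ is automatic, since $\fu_1,\fu_2\subset\fu_3$. This proves smoothness. The dimension is $\dim\fa+3|R^+|$, because $\fu_i$ and the flag variety of $L_i$ have total dimension $|R^+|$.

(2) The existence of $gP_3$ satisfying \eqref{equ:Z} is a closed condition on $\calL$. At $t=0$, it gives $\xi_i\in g\fu_3$ for all $i$. The second claim follows from the definition of transversality.

(3) Finiteness follows from (2), as $\Lambda$ is a cone. We compute the fiber over a generic point $(\bfE,t)$.

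Use the Killing form to regard $t_i$ as a character $\tau_i$ of $\fp_i$. On the double coset $D_i=g_iBx_iP_i$, let $\omega_i$ be the logarithmic differential of the multivalued function
\[g_ibx_ip\longmapsto b^{x_i\tau_i}p^{\tau_i}.\]
Identify $T_gG$ and $T_g^*G$ with $\fg$ by right translation and the Killing form. Then $T_gD_i=\fb_{E_i}+g\fp_i$. A covector $\xi_i$ restricts to $\omega_i$ on this space exactly when it satisfies \eqref{equ:Z} and the first two conditions in \eqref{equ:L}. Conversely, the proof of (1) shows that these conditions force $g\in D_i$.

Since $\sum t_i=0$, the form $\omega_1+\omega_2+\omega_3$ on $D_1\cap D_2\cap D_3$ descends to a form $\omega$ on $Y_\bfE$. By transversality, the conormal bundle of $D_1\cap D_2\cap D_3$ is the direct sum of the conormal bundles of the $D_i$. So $\omega$ vanishes exactly where the $\omega_i$ have extensions $\xi_i$ with sum zero, and these extensions are unique. This identifies the fiber of $\calZ$ with the zero scheme of $\omega$.

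Choose a Bott--Samelson resolution of the closure of $D_i/P_i$, and pull it back to $G/P_3$. By Kleiman's theorem, the fiber product $\bar Y$ of these three varieties over $G/P_3$ is a smooth projective compactification of $Y_\bfE$, with a normal crossing boundary $\partial$. The form $\omega$ has logarithmic poles along $\partial$. By the Chevalley formula, its residue along a component coming from the $i$-th resolution is $\pm\tau_i(\check\beta)$ for some root $\beta$ of $\fu_i$. This is nonzero. Hence $\omega$, as a section of $\Omega^1_{\bar Y}(\log\partial)$, has no zero on $\partial$. Its zero scheme is then projective and contained in the affine space $D_3/P_3$, so it is finite. As in \cite{Si96}, its length is
\[\int_{\bar Y}c_d\big(\Omega^1_{\bar Y}(\log\partial)\big)=(-1)^d\chi(Y_\bfE).\qedhere\]
\end{proof}

\section{Opers and the Gaudin algebra}\label{sec:opers}
In this section, we collect the facts on opers that we need, and reduce the main theorems to one statement. General references are \cite{BD05,F04b}.

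\subsection{Definition and local normal forms}
Let $f_i\in\fg$ be root vectors for $-\alpha_i$, and complete $f=\sum f_i$ and $2\crho$ to an $\mathfrak{sl}_2$-triple $(e,2\crho,f)$. The centralizer of $e$ has a basis $p_1,\dots,p_r$, where $p_j$ has height $d_j-1$ and $\sum d_j=|R^+|+r$. By Kostant's theorem, $f+\sum\bbC p_j$ maps isomorphically to $\ft/W$, and $f+\fb\simeq U\times(f+\sum\bbC p_j)$.

In a local coordinate $z$, an \emph{oper} is a $B$-gauge equivalence class of connections $\partial_z+\sum\psi_i(z)f_i+b(z)$, with $\psi_i$ invertible and $b$ valued in $\fb$. It has a unique representative
\begin{equation}\label{equ:canonical}
\partial_z+f+\sum_jq_j(z)p_j.
\end{equation}
It has a regular singularity at $z=0$ if each $q_j$ has a pole of order at most $d_j$. The gauge transformation $\crho(z)$ then brings it to the form
\begin{equation}\label{equ:log}
\partial_z+z^{-1}(a_0+za_1+z^2a_2+\cdots),\qquad a_0\in f+\fb,\quad a_l\in\fb\ \ (l\geq1).
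\end{equation}
The image of $a_0$ in $\ft/W$ is the \emph{exponent}. We specify it by a representative in $\ft$.

Let $D=\{0,1,\infty,z_1,\dots,z_m\}\subset\bbP^1$, with $m\geq0$. The opers on $\bbP^1\setminus D$ with regular singularities form an affine space $\Op_D$, modeled on $\bigoplus_jH^0(\bbP^1,\Omega^1(D)^{\otimes d_j})$. The exponents define a trivial fibration $\Op_D\to(\ft/W)^{m+3}$, whose fibers are affine spaces of dimension
\begin{equation}\label{equ:dim}
\sum_j\big((m+1)d_j+1-(m+3)\big)=N+m|R^+|.
\end{equation}

The next lemma is a version with parameters of a normal form in \cite[Section 2]{FG06}.

\begin{lem}\label{lem:normal}
Let $\delta$ be a regular dominant cocharacter, $A$ a commutative $\bbC$-algebra, and $\tau\in\ft\otimes A$. Assume that $\alpha(\tau)-l$ is invertible for all $\alpha>0$ and all integers $0<l<\alpha(\delta)$. Then an $A$-family of opers \eqref{equ:log} with exponent $\tau-\delta$ can be brought by an element of $B(A[z,z^{-1}])$ to the form
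\begin{equation}\label{equ:normal}
\partial_z+\sum_iz^{\alpha_i(\delta)-1}f_i+\frac{\tau+n}{z}+b(z),
\end{equation}
where $n\in\fn\otimes A$, and $b(z)$ is $\fb$-valued and regular at $0$.
\end{lem}
\begin{proof}
By Kostant's theorem, we may assume $a_0=f+\tau-\delta$. For $x\in\fn\otimes A$ and $l\geq1$, the gauge transformation $\exp(z^lx)$ preserves the form \eqref{equ:log}, fixes $a_0,\dots,a_{l-1}$, and adds $-(l+\ad a_0)x$ to $a_l$. Let $\fg_{\leq l}$ be the sum of the eigenspaces of $\ad\delta$ with eigenvalue at most $l$. On $\fg/\fg_{\leq l}$, the operator $l+\ad a_0$ is triangular, with invertible diagonal entries $l+\alpha(\tau)-\alpha(\delta)$. So finitely many steps achieve $a_l\in\fg_{\leq l}\otimes A$ for all $l\geq1$. Now apply $\delta(z)^{-1}$.
\end{proof}

When $\tau=0$ and $\delta=\mu+\crho$, the $|R^+|$ equations $n=0$ are called the \emph{no-monodromy conditions} for the exponent $-\mu-\crho$. The name is justified, also over non-reduced bases, by the case $\tau=0$ of the following classical fact.

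\begin{lem}\label{lem:monodromy}
Let $A$ be a finite dimensional local $\bbC$-algebra and $\tau$ a cocharacter of $T$. Let $\nabla=\partial_z-\xi/z+a(z)$, where $\xi\in\tau+\fn\otimes A$ and $a$ is holomorphic at $0$ with values in $\fg\otimes A$. Then $\nabla$ has trivial monodromy if and only if a holomorphic gauge transformation takes it to $\partial_z-\tau/z$. This holds if $\xi=\tau$ and $a$ takes values in the sum of the non-positive eigenspaces of $\ad\tau$.
\end{lem}
\begin{proof}
After conjugating by $U(A)$, we have $\xi=\tau-y_0$, where $y_0\in\fn\otimes A$ commutes with $\tau$. The transformation $\exp(z^lx)$ adds $-(l-\ad\xi)x$ to the coefficient of $z^{l-1}$. Hence we can reach the form
\[\partial_z-\tau/z+\sum_{l\geq0}z^{l-1}y_l,\qquad[\tau,y_l]=ly_l.\]
The resulting formal transformation converges because the pole is simple. Applying $\tau(z)^{-1}$ gives $\partial_z+y/z$, where $y=\sum y_l$ is nilpotent. The monodromy $\exp(-2\pi\sqrt{-1}\,y)$ is trivial only when $y=0$. Under the last hypothesis of the lemma, the whole computation takes place in the non-positive eigenspaces, so all the $y_l$ vanish.
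\end{proof}

\subsection{The Gaudin algebra}
The Gaudin algebra $\calA\subset(U(\cg)^{\otimes(m+2)})^{\cg}$ of the points $0,1,z_1,\dots,z_m$ is isomorphic to $\bbC[\Op_D]$, see \cite{FFR94,F04b}. Under this isomorphism, the centers of the tensor factors are the functions of the exponents at the finite points, and the center of the diagonal $U(\cg)$ consists of the functions of the exponent at $\infty$. Fix dominant integral weights $\mu_1,\dots,\mu_m$, and let
\[V=V(\mu_1)\otimes\cdots\otimes V(\mu_m).\]

\begin{thm}[{Rybnikov \cite[Theorem 3.2]{R20}}]\label{thm:rybnikov}
Let $\lambda,\mu,\nu$ be dominant integral weights. Consider the subscheme of $\Op_D$ where the exponents at $0,1,z_a,\infty$ are
\[-\lambda-\crho,\qquad-\mu-\crho,\qquad-\mu_a-\crho,\qquad\nu+\crho,\]
and the no-monodromy conditions hold at all the finite points. Its coordinate ring is isomorphic to $(V(\lambda)\otimes V(\mu)\otimes V)[\nu]$ as an $\calA$-module.
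\end{thm}
In \textit{loc. cit.}, this is stated for the direct sum over all $\nu$, with no condition on the exponent at $\infty$. The version above follows by decomposing under the diagonal center.

\subsection{Reduction of the main theorems}
Let $q_0$ be an eigenvalue of $\calA$ on $V^{\cg}=(\bbC\otimes\bbC\otimes V)[0]$. By Theorem \ref{thm:rybnikov}, it is an oper with trivial monodromy, which is regular at $0,1,\infty$. In a horizontal trivialization, its $B$-structure is a map $\gamma:\bbP^1\to\calB$. This gives a triple
\[\bfE(q_0):=(\gamma(0),\gamma(1),\gamma(\infty)),\]
well defined up to the action of $G$.

For a weight $\lambda$ such that $\alpha_i(\lambda)$ is a non-negative integer for all $i\in I$, let $M_I(\lambda)$ be the parabolic Verma module. If $\check f_i$ are the Chevalley generators of $\cn_-$, then as an $\cn_-$-module,
\begin{equation}\label{equ:verma}
M_I(\lambda)=U(\cn_-)\Big/\sum_{i\in I}U(\cn_-)\check f_i^{\,\alpha_i(\lambda)+1}.
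\end{equation}
In the setting of Section \ref{sec:Chern}, define for $t\in\fa$ the $\calA$-module
\[\calH_t:=\big(M_{I_1}(t_1+\lambda_u)\otimes M_{I_2}(t_2+\lambda_v)\otimes V\big)[t_1+t_2+\lambda_w].\]
This makes sense because $u$ and $v$ are minimal in their cosets. By Equation \eqref{equ:verma}, the underlying finite dimensional vector space does not depend on $t$. The action of $\calA$ depends polynomially on $t$.

\begin{thm}\label{thm:general}
Assume that $\mult(q_0,V^{\cg})=1$ and that $\bfE(q_0)$ is free. Then
\[\mult(q_0,\calH_0)\geq(-1)^dc.\]
Equality holds if $\bfE(q_0)$ is transverse.
\end{thm}

To apply it, we need the following lemma.

\begin{lem}\label{lem:existence}
Let $V=V_k$ be as in Equation \eqref{equ:V}, so that $\dim V^{\cg}=1$. If $k$ is large and the points $z_a$ are generic, then $\bfE(q_0)$ is transverse. If $m=0$ and $V=\bbC$, then $\bfE(q_0)$ is free.
\end{lem}
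\begin{proof}
Let $y$ be a coordinate on $\bbP^1$ with its pole at the point carrying $V(k\crho)$. Let $\psi_i(y)$ be a polynomial of degree $k$ vanishing at the points carrying $V(\varpi_i)$. The equation $g'=g\sum\psi_if_i$ has a polynomial solution $g(y)\in U^-$. Hence the oper $\partial_y+\sum\psi_if_i$ has trivial monodromy, and its map to $\calB$ is $g(y)B$. Its exponents are $-\varpi_i-\crho$ at the roots of $\psi_i$, and $-(k+1)\crho$ at $y=\infty$. So it equals $q_0$.

Transversality is an open condition on the points $z_a$, and it suffices to find one example. Put the three points $z=0,1,\infty$ at $y=0,1,2$, and normalize $g(0)=1$. The subgroups $\exp(\bbC f_i)$ generate $U^-$. Thus, if the $\psi_i$ are allowed to be step functions on the interval $[0,2]$, the pair $(g(1),g(2))$ takes every value in $U^-\times U^-$. Some of these values give transverse triples. Approximating the step functions in the $L^1$ norm, we obtain polynomials with the same property. For every large $k$, a small perturbation makes them of degree $k$, with all their roots distinct and different from $0,1,2$.

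If $V=\bbC$, we can take $\psi_i=1$, and $\gamma$ is an orbit of the principal $\mathrm{PGL}_2$. So $\bfE(q_0)$ is conjugate to $(B,w_0B,\exp(f)B)$. An element $h$ of the three Borel subalgebras lies in $\ft$ and satisfies $\exp(-f)h\in\fb$. This forces $[f,h]=0$, hence $h=0$.
\end{proof}

Take $I_1=I_2=\emptyset$. Theorem \ref{thm:main} follows from Theorem \ref{thm:general} and the first part of Lemma \ref{lem:existence}. For $V=\bbC$, the space $\calH_0$ is the subspace of $U(\cn_-)$ of weight $\lambda_w-\lambda_u-\lambda_v$. So Theorem \ref{thm:bound} follows from the second part.

\begin{examp}
\begin{enumerate}
\item In type $A_2$, let $u=s_1$, $v=s_2$ and $w=w_0$. The bound is $\calP(\check\alpha_1+\check\alpha_2)=2$, and $c_{u,v}^w=-2$ by \cite{Su19}.
\item In type $B_2$ with $\alpha_1$ long, let $u=v=s_1$ and $w=s_2s_1$. Then $c_{u,v}^w=2$, since two hyperplanes cut a conic on a quadric threefold. The bound is again $\calP(\check\alpha_1+\check\alpha_2)=2$. With roots in place of coroots, the argument of the partition function would be $\alpha_2$, and the inequality would fail. So the dual Lie algebra is necessary.
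\end{enumerate}
\end{examp}

We record two consequences.

\begin{cor}\label{cor:BK}
If $c_{u,v}^w\neq0$, then $\lambda_u+\lambda_v-\lambda_w$ is a sum of positive coroots. If $\lambda_u+\lambda_v=\lambda_w$, then $|c_{u,v}^w|\leq1$.
\end{cor}
The Belkale--Kumar constant of $G/B$ equals $c_{u,v}^w$ if the inversion set of $w$ is the disjoint union of those of $u$ and $v$, and it is zero otherwise \cite{BK06}. In the first case, $\lambda_u+\lambda_v=\lambda_w$. Thus the corollary contains the theorem of \cite{FR23}.

\begin{cor}\label{cor:support}
If $u\leq u'$ in the Bruhat order, then $|c_{u',v}^w|\leq|c_{u,v}^w|$. Moreover, $c_{u,v}^w\neq0$ if and only if the intersection in Equation \eqref{equ:euler} is non-empty.
\end{cor}
\begin{proof}
The functor $X\mapsto(X\otimes M(\lambda_v)\otimes V_k)[\lambda_w]$ is exact on weight modules, because $M(\lambda_v)$ is free over $U(\cn_-)$. Apply it to the inclusion $M(\lambda_{u'})\subset M(\lambda_u)$ and use Theorem \ref{thm:main}. This proves the first claim. If the intersection is non-empty, its closure has positive degree for an ample class. By the Chevalley formula, $c_{u',v}^w>0$ for some $u'\geq u$ with $\ell(u')=\ell(w)-\ell(v)$. Hence $c_{u,v}^w\neq0$.
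\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:proof}
We first map a neighborhood of $q_0$ to the bundle $\calL$. We then identify the spectrum of $\calH_t$ near $q_0$ with the preimage of $\Lambda$, and count the points of this preimage.

\subsection{From opers to Fuchsian systems}\label{sec:phi}
Number the points $0,1,\infty$ by $i=1,2,3$. Let $\calS\subset\Op_D\times\fa$ be the subscheme of pairs $(q,t)$ such that $q$ has exponent $-x_it_i-\crho$ at the $i$-th point, has exponent $-\mu_a-\crho$ at $z_a$, and satisfies the no-monodromy conditions at every $z_a$. Modulo $W$, the first three exponents are
\begin{equation}\label{equ:exponents}
-(t_1+\lambda_u)-\crho,\qquad-(t_2+\lambda_v)-\crho,\qquad(t_1+t_2+\lambda_w)+\crho.
\end{equation}
The point $o=(q_0,0)$ lies in $\calS$. By Equation \eqref{equ:dim}, $\dim_o\calS\geq N+\dim\fa$.

On a small affine neighborhood $\calS'$ of $o$, we apply Lemma \ref{lem:normal} to the universal oper. We take $(\delta,\tau)=(\crho,-x_it_i)$ at the $i$-th point, and $(\delta,\tau)=(\mu_a+\crho,0)$ at $z_a$. The forms \eqref{equ:normal} extend the $B$-bundle of the oper to $\bbP^1\times\calS'$. The connection on the induced $G$-bundle is regular at the $z_a$, and it has at most simple poles at $0,1,\infty$.

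Over $o$, the connection has no poles, so the $G$-bundle is trivial. The trivial $G$-bundle on $\bbP^1$ is rigid. After shrinking $\calS'$, our $G$-bundle is therefore pulled back from $\calS'$. It is trivial along an unmarked point of $\bbP^1$, hence trivial. In a trivialization, the connection reads
\begin{equation}\label{equ:fuchs}
\partial_z-\frac{\xi_1}{z}-\frac{\xi_2}{z-1}.
\end{equation}
Put $\xi_3=-\xi_1-\xi_2$, so that the residue at the $i$-th point is $-\xi_i$. Let $E_i$ be the value of the $B$-structure at that point. By \eqref{equ:normal}, these data satisfy \eqref{equ:L}. Shrinking once more, we get a morphism over $\fa$,
\[\phi:\calS'\to\calL,\qquad\phi(o)=(\bfE(q_0),0,0).\]

Choose analytic coordinates $\theta$ on $\calB^3$, centered at $\bfE(q_0)$. Complete $t$ to linear coordinates $(\eta,t)\in\bbC^N\times\fa$ on the nearby fibers of $\calL$.

\begin{lem}\label{lem:graph}
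Near $o$, the map $\phi$ is an isomorphism onto a graph $\{\theta=h(\eta,t)\}$, where $h$ is holomorphic and $h(0,0)=0$.
\end{lem}
\begin{proof}
The zero fiber of $(\eta,t)\circ\phi$ is defined by $t=0$ and $\xi=0$. These are the equations in Theorem \ref{thm:rybnikov} for $\lambda=\mu=\nu=0$. Since $\mult(q_0,V^{\cg})=1$, the fiber is a reduced point near $o$. So $(\eta,t)\circ\phi$ embeds the germ of $\calS'$ in $\bbC^N\times\fa$. It is an isomorphism of germs, because $\dim_o\calS'\geq N+\dim\fa$.
\end{proof}

\subsection{The spectrum for generic weights}
Let $\calM:=\phi^{-1}(\Lambda)$, with its natural scheme structure, and let $\calM_t$ be its fiber over $t\in\fa$. Call $t\in\fa^\circ$ \emph{large} if $t_1,t_2$ are integral and $\alpha_j(t_i)\gg0$ for $i=1,2$ and all $j\notin I_i$. The large points are Zariski dense in $\fa$. For such $t$, the weights $t_1+\lambda_u$, $t_2+\lambda_v$ and $t_1+t_2+\lambda_w$ are dominant. Only weights at bounded distance from the highest weights enter the definition of $\calH_t$, so
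\begin{equation}\label{equ:large}
\calH_t=\big(V(t_1+\lambda_u)\otimes V(t_2+\lambda_v)\otimes V\big)[t_1+t_2+\lambda_w].
\end{equation}

\begin{lem}\label{lem:large}
For large $t$, the subscheme $\calM_t\subset\calS'_t$ is defined by the no-monodromy conditions at $0$ and $1$.
\end{lem}
\begin{proof}
It is enough to compare the points with values in a finite dimensional local algebra $A$. By Lemma \ref{lem:monodromy}, the no-monodromy conditions say that the system \eqref{equ:fuchs} has trivial monodromy over $A$. By Proposition \ref{prop:degree}(1), we must show that this is equivalent to \eqref{equ:Z} for some $g\in G(A)$.

Suppose that \eqref{equ:Z} holds, say with $g=1$. Conjugating by the unipotent radical of $P_1$, we get $\xi_1=t_1$ and $\xi_2\in\fp_1\otimes A$. Since $t_1$ is dominant and $P_1\supset B^-$, the eigenvalues of $\ad t_1$ on $\fp_1$ are non-positive. By Lemma \ref{lem:monodromy}, the monodromy at $0$ is trivial. The same argument applies at $1$.

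Conversely, suppose that the monodromy is trivial. By Lemma \ref{lem:monodromy}, each $\xi_i$ is $G(A)$-conjugate to $t_i$. In a local coordinate $s$ at the $i$-th point, there is a fundamental solution $(1+O(s))s^{\xi_i}$. We may assume $\xi_3=t_3$.

Choose an irreducible representation of $G$ whose lowest weight line $\bbC y_0$ has stabilizer $P_1$, and let $\sigma$ be the lowest weight. The smallest eigenvalue of $t_1$ is $\sigma(t_1)$, with eigenspace $\bbC y_0$. The smallest eigenvalue of $t_2$ is $\sigma(t_2)$. In this representation, there is a single valued solution of \eqref{equ:fuchs} such that
\[y(z)=z^{\sigma(t_1)+\sigma(t_2)}\big(y_0+O(1/z)\big)\quad\text{as }z\to\infty.\]
The function $z^{-\sigma(t_1)}(z-1)^{-\sigma(t_2)}y(z)$ is holomorphic on all of $\bbP^1$, so it equals $y_0$. Substituting in \eqref{equ:fuchs} gives $\xi_1y_0=\sigma(t_1)y_0$. Write $\xi_1=gt_1$ with $g\in G(A)$. Then $g^{-1}y_0\in Ay_0$, and so $g\in P_1(A)$. Therefore $\xi_1\in t_1+\fu_1\otimes A$. In the same way, $\xi_2\in t_2+\fu_2\otimes A$.
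\end{proof}

Choose a Zariski open set $\calU\subset\Op_D\times\fa$ with $\calU\cap\calS=\calS'$.

\begin{prop}\label{prop:spectrum}
There is a dense Zariski open set $\fa'\subset\fa^\circ$ with the following property. If $t\in\fa'$ and $(q,t)\in\calU$, then $\mult(q,\calH_t)$ is the length of $\calM_t$ at $q$.
\end{prop}
\begin{proof}
For large $t$, this follows from Theorem \ref{thm:rybnikov}, Lemma \ref{lem:large}, and Equations \eqref{equ:exponents} and \eqref{equ:large}.

The modules $\calH_t$ are the fibers of a coherent sheaf $\calH$ on $\Op_D\times\fa$. Let $\Sigma\subset\calU$ be the reduced union of the supports of $\calH|_\calU$ and $\calO_\calM$. Its fibers over the large points are finite. Hence there is a dense open set $\fa'\subset\fa^\circ$, over which $\Sigma$ is finite \'etale and both sheaves are flat. Over $\fa'$, the two numbers to be compared are locally constant functions on $\Sigma$. Each connected component surjects onto $\fa'$, and so it contains a point with $t$ large. Thus the two functions agree.
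\end{proof}

\subsection{The fiber at $t=0$}
The triple $\bfE(q_0)$ need not be transverse, and then $\Lambda$ has positive dimensional fibers over $\calB^3\times\fa$. The next lemma shows that the graph in Lemma \ref{lem:graph} still meets $\Lambda$ properly.

\begin{lem}\label{lem:finite}
The scheme $\calM_0$ is finite.
\end{lem}
\begin{proof}
Suppose that it contains an irreducible curve, with function field $K$. Let $\nabla$ be the corresponding oper \eqref{equ:canonical}, acting on $\fg\otimes K(z)$. It is gauge equivalent to the system \eqref{equ:fuchs}. By Proposition \ref{prop:degree}(2), after a finite extension of $K$, this connection is an iterated extension of trivial connections of rank one.

As $\Op_D$ is affine, there is a discrete valuation of $K$ over $\bbC$ at which one of its coordinates has a pole. Extend it to the Gauss valuation of $K(z)$, with valuation ring $\calO$ and residue field $\bbC(z)$. Then $q_j\notin\calO$ for some $j$. After another finite extension, we can choose $s\in K$ of positive valuation such that all the $s^{d_j}q_j$ lie in $\calO$ and one of them is a unit. Conjugating by $\crho(s)$, we get
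\[s\nabla=s\partial_z+\ad\Big(f+\sum_js^{d_j}q_jp_j\Big).\]
This operator preserves the lattice $\fg\otimes\calO$. Its reduction is the adjoint action of an element of the Kostant slice over $\bbC(z)$ other than $f$. Hence the reduction is not nilpotent.

On the other hand, intersect the lattice with a filtration having trivial rank one quotients. The graded pieces are free $\calO$-modules of rank one. On a generator of such a piece, $\nabla$ acts by $a'/a$ for some $a\in K(z)^*$. A logarithmic derivative always lies in $\calO$. So $s\nabla$ reduces to zero on every graded piece, and its reduction is nilpotent. This is a contradiction.
\end{proof}

\subsection{End of the proof}
The point $\phi(o)$ is the origin of the coordinates $(\theta,\eta,t)$. If $c\neq0$, then the closed cone $\Lambda$ dominates $\calB^3$, so it contains the zero section of $\calL$. Thus, if $\phi(o)\notin\Lambda$, then $c=0$. In this case, Proposition \ref{prop:spectrum} and the continuity of eigenvalues give $\mult(q_0,\calH_0)=0$ as well.

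Assume now that $\phi(o)\in\Lambda$. For $0\leq s\leq1$, define a holomorphic map on a neighborhood of the origin in $\Lambda$ by
\[\pi_s(\theta,\eta,t)=\big(\theta-s\,h(\eta,t),\ t\big).\]
The source is pure dimensional, of the same dimension as the target. By Lemma \ref{lem:graph}, the fiber of $\pi_1$ over $(0,t)$ is the part of $\calM_t$ near $o$. By Lemma \ref{lem:finite}, the origin is isolated in its fiber. Hence $\pi_1$ restricts to a finite map from a small neighborhood of the origin onto a ball, with the origin as the only point over the center. Let $n$ be the degree of this map.

Over $\fa^\circ$, the variety $\Lambda$ is smooth, so this finite map is flat there. Therefore, for small $t\in\fa^\circ$, the part of $\calM_t$ near $o$ has length $n$. By Proposition \ref{prop:spectrum}, exactly $n$ eigenvalues of $\calH_t$, counted with multiplicity, tend to $q_0$ as $t\to0$ in $\fa'$. The modules $\calH_t$ form a continuous family on a fixed vector space, so
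\[\mult(q_0,\calH_0)=n.\]

It remains to compare $n$ with $|c|$. If $c=0$, then $\Lambda$ has no point over a transverse triple, by parts (1) and (3) of Proposition \ref{prop:degree}. So $\bfE(q_0)$ is not transverse, and there is nothing more to prove.

Let $c\neq0$. Choose a small $\theta_1$ representing a transverse triple, and let $x=(\theta_1,0,0)\in\Lambda$. By Proposition \ref{prop:degree}(2), near $x$ the set $\Lambda\cap\{t=0\}$ is the zero section, on which $h$ vanishes. Hence $x$ is the only point of $\pi_s^{-1}(\theta_1,0)$ in a neighborhood of $x$ which does not depend on $s$. By conservation of number, the local degree of $\pi_s$ at $x$ does not depend on $s$. The map $\pi_0$ is the projection in Proposition \ref{prop:degree}(3), and $x$ is the only point in its fiber. So this local degree is $|c|$.

The local degrees of $\pi_1$ along a fiber add up to $n$, and therefore $n\geq|c|$. If $\bfE(q_0)$ is transverse, we can take $\theta_1=0$, and then $n=|c|$. This proves Theorem \ref{thm:general}. \qed

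\section{Parabolic case}\label{sec:P}
We now apply Theorem \ref{thm:general} with non-empty sets $I_1,I_2$.

Let $B(\infty)$ be the crystal of $U(\cn_-)$, with Kashiwara's functions $\varepsilon_i$ and $\varepsilon_i^*$. Define $m_{u,v}^w(I_1,I_2)$ to be the number of $b\in B(\infty)$ of weight $\lambda_w-\lambda_u-\lambda_v$ such that
\[\varepsilon_i(b)\leq\alpha_i(\lambda_u)\ \text{ for }i\in I_1,\qquad\varepsilon_i^*(b)\leq\alpha_i(\lambda_v)\ \text{ for }i\in I_2.\]
It is at most $\calP(\lambda_u+\lambda_v-\lambda_w)$. When $V=\bbC$, Equation \eqref{equ:verma} identifies $\calH_t$ with the corresponding weight space of
\[U(\cn_-)\Big/\Big(\sum_{i\in I_1}\check f_i^{\,\alpha_i(\lambda_u)+1}U(\cn_-)+\sum_{i\in I_2}U(\cn_-)\check f_i^{\,\alpha_i(\lambda_v)+1}\Big).\]
The subspaces $\check f_i^{\,l}U(\cn_-)$ and $U(\cn_-)\check f_i^{\,l}$ are spanned by the canonical basis elements with $\varepsilon_i\geq l$ and $\varepsilon_i^*\geq l$ respectively, see \cite{K95}. Together with Equation \eqref{equ:large}, this gives, for $V=\bbC$ and large $t$,
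\begin{equation}\label{equ:LR}
\begin{split}
m_{u,v}^w(I_1,I_2)&=\dim\calH_0\\
&=\dim\Hom_{\cg}\big(V(t_1+t_2+\lambda_w),V(t_1+\lambda_u)\otimes V(t_2+\lambda_v)\big).
\end{split}
\end{equation}

Let $P\supset B$ be the parabolic subgroup of type $I$, with Weyl group $W_P$ and set of minimal coset representatives $W^P$. Denote by $c_{u,v}^w(P)$ the structure constants for the SSM classes of the opposite Schubert cells in $G/P$.

\begin{thm}\label{thm:Pcase}
Let $V_k$ and $q_0$ be as in Theorem \ref{thm:main}. For all $u,v,w\in W^P$,
\[(-1)^{\ell(w)-\ell(u)-\ell(v)}c_{u,v}^w(P)=\mult\Big(q_0,\big(M_I(\lambda_u)\otimes M_I(\lambda_v)\otimes V_k\big)[\lambda_w]\Big).\]
Moreover, $|c_{u,v}^w(P)|\leq m_{u,v}^w(I,I)$.
\end{thm}
\begin{proof}
By \cite[Section 5]{Su19}, $c_{u,v}^w(P)=\sum_{x,y\in W_P}c_{ux,vy}^w$. This is the number $c$ in Equation \eqref{equ:c} for $I_1=I_2=I$. Both claims now follow from Theorem \ref{thm:general}, Lemma \ref{lem:existence} and Equation \eqref{equ:LR}.
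\end{proof}

For the Schubert structure constants, the sets $I_1$ and $I_2$ can be chosen separately, which improves Theorem \ref{thm:bound}.

\begin{cor}\label{cor:schubert}
Let $u,v,w\in W$ with $\ell(w)=\ell(u)+\ell(v)$, and let $I_1=\{i\mid us_i>u\}$ and $I_2=\{i\mid vs_i>v\}$. Then
\[c_{u,v}^w\leq m_{u,v}^w(I_1,I_2).\]
\end{cor}
\begin{proof}
The Schubert classes of $u$ and $v$ are pulled back from the partial flag variety of type $I_3$. So $c_{u,v}^w=0$ unless $w$ is minimal in $wW_3$. If it is minimal, all the terms in Equation \eqref{equ:c} other than $c_{u,v}^w$ vanish for dimension reasons. Apply Theorem \ref{thm:general} with $V=\bbC$.
\end{proof}

\begin{rem}
For a Grassmannian and $\ell(w)=\ell(u)+\ell(v)$, the number $m_{u,v}^w(I,I)$ is a tensor product multiplicity for a Levi subalgebra with two blocks. Each block contributes the Littlewood--Richardson coefficient $c_{u,v}^w$. So the bound is the square of the true value in this case, and the factor $V_k$ in the equalities cannot simply be dropped in favor of counting all the eigenvalues.
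\end{rem}

\end{document}
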